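\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\al}{\alpha}

\newtheorem{dfn}{Definition}[section]
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{rmk}[dfn]{Remark}
\newenvironment{prf}{\noindent\textit{Proof}\ \ }{\hfill$\Box$\medskip}
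\newenvironment{prfn}[1]{\noindent\textit{Proof of #1}\ \ }{\hfill$\Box$\medskip}

\begin{document}

\title{Tau Structures without a Second Hamiltonian Structure:\\ Reduction to Rank One and Hodge Universality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the equivalence classes of tau-symmetric integrable Hamiltonian deformations of the principal hierarchy of an $n$-dimensional semisimple Frobenius manifold are in bijection with $n$-tuples of such classes for the Riemann hierarchy. No bihamiltonian structure is assumed. We deduce that the deformations with nonzero dispersion coefficients are, up to equivalence, the double ramification hierarchies of Hodge type, in every rank. At zero dispersion we show that this universality fails, which disproves part of a conjecture of Dubrovin, Liu, Yang and Zhang.
\end{abstract}

{\small\noindent\textbf{Mathematics Subject Classification (2020).} Primary 37K10; Secondary 53D45, 14H10.}

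\section{Introduction}

The principal hierarchy of a Frobenius manifold is an integrable system of hydrodynamic type whose solutions have tau functions. Dispersive deformations that keep this property govern the higher genus invariants of semisimple cohomological field theories, and their classification is a basic problem of the program set out in \cite{DZ}. Dubrovin, Liu and Zhang treated the bihamiltonian case in \cite{DLZ}. They started from an irreducible flat exact semisimple bihamiltonian structure of hydrodynamic type with $n$ components. Their main theorem \cite[Theorem 2.9]{DLZ} says that every deformation of this structure with constant central invariants yields a deformation of the principal hierarchy with a tau structure and the Galilean symmetry. It also says that these $n$ constants determine the logarithm of the tau function up to a differential polynomial.

The notion of a tau-symmetric deformation involves only one Hamiltonian structure, so one can ask for all such deformations. For $n=1$, where the principal hierarchy is the Riemann hierarchy, Dubrovin, Liu, Yang and Zhang conjectured that every nontrivial one is equivalent to a Hodge hierarchy \cite[Conjectures 1.7 and 6.1]{DLYZ}. In the formulation of \cite[Conjecture 3.7]{BR} the conjecture has three parts:
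\begin{enumerate}
\item the Hamiltonian $\int(u^3/6+a\,u_x^2+\cdots)$ has a unique standard form, with terms of even degree only;
\item if $a=0$, the deformation is trivial;
\item if $a\neq0$, the deformation is determined by $a$ and the coefficients of $u_{xx}^g$, $g\ge2$.
\end{enumerate}
Buryak and Rossi \cite{BR} obtained a standard form in which odd degrees are allowed, and realized all values of the parameters in part 3 by double ramification (DR) hierarchies. Hern\'andez Iglesias \cite{HI} recently proved part 3, and with it the whole conjecture for $a\ne0$. The case $a=0$ is left open there. For $n>1$ we know of no classification beyond the bihamiltonian one.

In this paper we remove the bihamiltonian and irreducibility assumptions from the classification of \cite{DLZ}. We show that the problem for any semisimple Frobenius manifold is equivalent to $n$ independent copies of the problem in rank one, with no condition on the dispersion. Together with \cite{BR,HI}, this gives Hodge universality in every rank when the dispersion coefficients are nonzero. We then settle the conjecture at $a=0$: part 1 is true and part 2 is false. For every $g\ge9$ there is a nontrivial tau-symmetric deformation whose Hamiltonian begins with $\int(u^3/6+u_{xx}^g)$.

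The reduction to rank one is modelled on the Givental--Teleman classification \cite{Gi,Te}. It uses flows on the set of hierarchies that are bilinear in conserved densities and fluxes. Bilinear deformations of this kind are known in physics \cite{BBL,SZ}, and the action of the Givental group on hierarchies that come from cohomological field theories was computed in \cite{BPS}. Here the flows act on arbitrary tau-symmetric hierarchies. The counterexamples are built from quasi-Miura transformations, as in \cite{Du,LZ}. The new tool is a residue at the critical points of $u(x)$, which detects whether a functional is polynomial.

Sec.\,\ref{sec-main} contains the definitions and the main results. In Sec.\,\ref{sec-special} we bring deformations to a special form. In Sec.\,\ref{sec-flows} we construct the bilinear flows, and in Sec.\,\ref{sec-split} we complete the reduction to rank one. Sec.\,\ref{sec-riemann} treats the Riemann hierarchy and gives the counterexamples. Sec.\,\ref{sec-DR} proves universality at nonzero dispersion, and Sec.\,\ref{sec-concl} lists what remains open. The Appendix passes from formal to holomorphic coefficients.

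\section{Some notions and the main results}\label{sec-main}

Let $D\subset\C^n$ be a polydisc centered at the origin. Let $M$ be a holomorphic Frobenius manifold structure on $D$, semisimple at every point, with flat coordinates $v^1,\dots,v^n$, metric $\eta_{\al\beta}$, structure constants $c^\gamma_{\al\beta}(v)$ and unit $Z=\p/\p v^1$. No Euler vector field is required. Locally, the holomorphic bihamiltonian structures considered in \cite{DLZ} carry such a structure \cite[Sec.\,3]{DLZ}. We write $e_1,\dots,e_n$ for the idempotents of $T_0M$, and put $\eta_i=\eta(e_i,e_i)\neq0$ and $v_\al=\eta_{\al\beta}v^\beta$.

Let $\A$ be the algebra of differential polynomials, completed with respect to the \emph{degree}, $\deg v^{\al,s}=s$. Its coefficients are either holomorphic functions on $D$ or formal power series at the origin. The main results hold in both settings. Let $\p$ be the total derivative and $\F=\A/\p\A$ the space of local functionals. The part of degree $k$ of a functional $G$ is denoted by $G^{[k]}$. The Hamiltonian structure $P=\eta^{\al\beta}\p$ assigns to $G\in\F$ the evolutionary derivation $\p_G$ given by
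\[
\p_Gv^\al=\eta^{\al\beta}\p\frac{\delta G}{\delta v^\beta},\qquad\text{and}\qquad \{F,G\}=\p_GF .
\]
The vector field $Z$ acts on $\A$ and $\F$, and we have $ZG=\int\delta G/\delta v^1$ and $[Z,\p_G]=\p_{ZG}$.

The principal hierarchy has the Hamiltonian densities $h_{\al,p}(v)$ defined by
\[
h_{\al,-1}=v_\al,\qquad \frac{\p^2h_{\al,p}}{\p v^\beta\p v^\gamma}=c^\sigma_{\beta\gamma}\frac{\p h_{\al,p-1}}{\p v^\sigma},\qquad h_{\al,p}=O(v^2)\quad(p\ge0).
\]
They satisfy $Zh_{\al,p}=h_{\al,p-1}$ and $h_{1,0}=\frac12v_\al v^\al$. Any other calibration differs from this one by constants and a triangular linear substitution commuting with $Z$. Such a change does not affect the classification problem.

\begin{dfn}[{\cite[Definitions 5.1, 5.6]{DLZ}}]\label{def-def}
A \emph{tau-symmetric integrable Hamiltonian deformation}, or simply a \emph{deformation}, consists of a Hamiltonian structure $\tilde P$ and densities $\tilde h_{\al,p}$, $p\ge-1$, with the following properties.
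\begin{itemize}
\item[i)] $\tilde P-P$ has only terms of degree $\ge3$, and $\tilde h_{\al,p}-h_{\al,p}$ has only terms of degree $\ge2$.
\item[ii)] The functionals $H_{\al,p}=\int\tilde h_{\al,p}$ commute with respect to $\tilde P$.
\item[iii)] Their flows $\p_{\al,p}$ satisfy $\p_{\al,p}\tilde h_{\beta,q-1}=\p_{\beta,q}\tilde h_{\al,p-1}$ for $p,q\ge0$.
\end{itemize}
Two deformations are \emph{equivalent} if a Miura type transformation $e^Y$, with $Y$ an evolutionary vector field of degree $\ge1$, carries $\tilde P$ and the $H_{\al,p}$ of the first to those of the second.
\end{dfn}

The tau structure of a deformation is given by $\p\tilde\Omega_{\al,p;\beta,q}=\p_{\beta,q}\tilde h_{\al,p-1}$, the parts of degree zero being fixed once and for all. The $\tilde\Omega_{\al,p;\beta,q}$ are the second derivatives of $\log\tau$ with respect to the times. We denote the set of equivalence classes by $\Def(M)$. For the Riemann hierarchy, where $n=1$, $\eta=1$ and $h_{1,p}=u^{p+2}/(p+2)!$, we denote it by $\fD$.

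\begin{dfn}[cf. \cite{BR}]
A \emph{special deformation} is a family of functionals $H_{\al,p}=\int h_{\al,p}+(\text{terms of degree}\ge2)$ that commute with respect to $P$ and satisfy
\[
H_{\al,-1}=\int v_\al,\qquad ZH_{\al,p}=H_{\al,p-1}\quad(p\ge0).
\]
\end{dfn}

A special deformation is a deformation, with the densities $\tilde h_{\al,p-1}=\delta H_{\al,p}/\delta v^1$ used in \cite{DZ,BDGR,DLZ}. Indeed, $\p\tilde h_{\al,p-1}=\p_{\al,p}v_1$, so tau symmetry follows from the commutativity of the flows. Since $[Z,\p_{\al,p}]=\p_{\al,p-1}$, it has the Galilean symmetry $Z+\sum t^{\al,p+1}\p_{\al,p}$.

Let $u^1,\dots,u^n$ be the linear coordinates dual to $e_1,\dots,e_n$. The part of $H_{1,1}^{[2]}$ that is quadratic in the fields is the integral of a unique quadratic form in the $u^i_x$. We write the coefficient of $(u^i_x)^2$ in this form as $\eta_ia_i$, and call $a_1,\dots,a_n$ the \emph{dispersion coefficients}. They depend only on the equivalence class, as we will see. For $n=1$ we write $a$.

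\begin{thm}\label{thm-A}
For any $M$ as above the following statements hold.
\begin{itemize}
\item[i)] Every deformation is equivalent to a special one, which has the Galilean symmetry. The logarithms of the tau functions of equivalent deformations differ by a differential polynomial.
\item[ii)] There is a bijection
\[
\Def(M)\longrightarrow\fD^n .
\]
It sends the undeformed hierarchy to the $n$-tuple of undeformed hierarchies, and the dispersion coefficient of the $i$-th component is $a_i$.
\item[iii)] Every deformation is equivalent to a special one with terms of even degree only.
\end{itemize}
\end{thm}

To state the second result, take $\gamma\in\C^n$ and complex numbers $s=(s_{i,h})$, $1\le i\le n$, $h\ge2$. Put
\begin{equation}\label{omega}
\omega^{\gamma,s}_{g,N}(e_i,\dots,e_i)=\eta_i\,\gamma_i^{\,g}\exp\Big(\sum_{h\ge2}s_{i,h}\,\ch_{2h-3}\Big)\in H^*(\oM_{g,N}),
\end{equation}
where $\ch_j$ are the Chern characters of the Hodge bundle, and let $\omega^{\gamma,s}$ vanish on mixed insertions. This is a partial cohomological field theory in the sense of \cite{LRZ}, that is, the gluing axiom is imposed at separating nodes only.

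By Givental's theorem \cite{Gi,Te} there is a series $R(z)=1+O(z)$ with $R(z)R^*(-z)=1$ whose unit-preserving action on the genus zero part of \eqref{omega} gives the germ of $M$. Fix such an $R$. Let $c^{\gamma,s}=R.\omega^{\gamma,s}$ be given by the graph sum of \cite[Sec.\,2]{PPZ}, restricted to stable trees. It is again a partial cohomological field theory, since only trees arise when a tree is pulled back by a separating gluing map or a forgetful map (cf. \cite[Sec.\,4]{ABLR} and \cite[Sec.\,2.2]{BR}). Its DR hierarchy \cite{Bu,BDGR} is a formal special deformation of the principal hierarchy of $M$, which we denote by $\DR(\gamma,s)$.

\begin{thm}\label{thm-B}
Every deformation with $a_1\cdots a_n\ne0$ is formally equivalent to $\DR(\gamma,s)$ for exactly one pair $(\gamma,s)$, and $\gamma_i=-24a_i$. Every pair with $\gamma_1\cdots\gamma_n\neq0$ arises in this way from exactly one class of holomorphic deformations on $D$.
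\end{thm}

Thus $n$ free constants appear in each positive even degree, while the family of \cite{DLZ} has $n$ constants in all. The assumption on the $a_i$ cannot be dropped.

\begin{thm}\label{thm-C}
For $g\ge9$ let $N_g=\sum_{0\le m\le(g-9)/3}p(m)$, where $p(m)$ is the number of partitions of $m$. There is an injective map $\prod_{g\ge9}\C^{N_g}\to\fD$ whose image consists of classes with $a=0$. For every $g\ge9$ this image contains a nontrivial deformation of the Riemann hierarchy with
\begin{equation}\label{counter}
H_{1,1}=\int\Big(\frac{u^3}{6}+u_{xx}^{\,g}+\text{terms of degree}>2g\Big).
\end{equation}
\end{thm}

A nontrivial Hodge hierarchy has $a\neq0$, so \eqref{counter} is not equivalent to any Hodge hierarchy. By Theorem \ref{thm-A}, every $M$ has nontrivial deformations with $a_1=\dots=a_n=0$, and these are not equivalent to any $\DR(\gamma,s)$.

\section{Special deformations}\label{sec-special}

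In the coordinates $u^i$ we have $Z=\sum_i\p/\p u^i$ and $\p_Gu^i=\eta_i^{-1}\p(\delta G/\delta u^i)$. We relabel the Hamiltonians by setting $H^i_m=e_i^\al H_{\al,m-2}$ for $m\ge1$, so that $H_{1,1}=\sum_iH^i_3$. For a pair $C=(i,m)$ we write $H_C=H^i_m$, $\p_C=\p_{H_C}$ and $C^-=(i,m-1)$. Put
\[
E^i_m=\int\eta_i\frac{(u^i)^m}{m!}.
\]
The family $E$ consists of $n$ uncoupled Riemann hierarchies.

Give $u^{i,s}$ the \emph{weight} $s+1$. Formal functionals are arbitrary series of components of fixed weight, and each component is a polynomial. If $G$ has weight $w$, then $\p_G$ raises the weight by $w-1$. A nonzero functional of degree $k\ge1$ has at least two factors, so its weight is at least $k+2$. The recursion for $h_{\al,p}$ shows that $(H^i_m)^{[0]}$ is $E^i_m$ plus terms of higher weight.

\begin{lem}\label{lem-rigid}
Let $H=\sum_iE^i_3+(\text{terms of higher weight})$, and let $\{G,H\}=0$. Then the part of $G$ of lowest weight has degree zero. In particular, $G=0$ if $G^{[0]}=0$.
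\end{lem}
\begin{prf}
The homogeneous components of the part of lowest weight are conserved by the system $u^i_t=u^iu^i_x$. By \cite[Theorem A.2]{DLZ}, a semi-Hamiltonian system $u^i_t=A^i(u)u^i_x$ with $A^i\ne A^j$ for $i\neq j$ and $\p A^i/\p u^i\neq0$ has no nonzero conserved functional of positive degree. This applies here, on the open set where the $u^i$ are distinct.
\end{prf}

The lemma applies to the Hamiltonian $H_{1,1}$ of any deformation with $\tilde P=P$, and to $H_{1,1}^{[0]}$. Its last assertion also holds for holomorphic functionals, by Taylor expansion.

\begin{prp}\label{prp-special}
\begin{itemize}
\item[i)] A Miura type transformation $e^Y$ with $\deg Y\ge2$ carries any deformation to one with $\tilde P=P$ whose Hamiltonians form a special deformation.
\item[ii)] For a deformation of the latter kind there is $f\in\A$ such that
\[
\tilde h_{\al,p-1}=\frac{\delta H_{\al,p}}{\delta v^1}+\p\,\p_{\al,p}f,\qquad p\ge0 .
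\]
\end{itemize}
\end{prp}
\begin{prf}
The Poisson cohomology of $P$ vanishes in positive degrees \cite{Ge,DMS}, so we may assume $\tilde P=P$. The functionals $\int v_\al$ and $\frac12\int v_\al v^\al$ commute with all functionals. By Lemma \ref{lem-rigid} they equal $H_{\al,-1}$ and $H_{1,0}$. Hence $\p_{1,0}=\p$, and $\tilde h_{1,-1}=v_1+\p b$ with $b$ of degree $\ge1$. Tau symmetry gives $\p\tilde h_{\al,p-1}=\p_{\al,p}\tilde h_{1,-1}$, so that
\begin{equation}\label{dens}
\tilde h_{\al,p-1}=\frac{\delta H_{\al,p}}{\delta v^1}+\p_{\al,p}b .
\end{equation}
Put $G=\int b$. Integrating \eqref{dens} we get $H_{\al,p-1}=(Z-\p_G)H_{\al,p}$.

Conjugation of $Z-\p_G$ by $e^{\p_B}$, where $\deg B\ge1$, replaces $G$ by $G+ZB$ plus terms of higher degree. Since $Z$ is surjective on functionals of each degree, we can remove $G$ degree by degree. This proves i).

If the Hamiltonians are special, then $\p_GH_{\al,p}=0$. So $G=0$ by Lemma \ref{lem-rigid}, that is, $b=\p f$. Now ii) follows from \eqref{dens}.
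\end{prf}

From here to the end of Sec.\,\ref{sec-split} the coefficients are formal, unless stated otherwise. By Lemma \ref{lem-rigid}, the part of lowest weight of the Hamiltonian $H^i_m$ of a special deformation has degree zero, so it is $E^i_m$. Special deformations are therefore instances of the following notion, in which the dispersionless limit is allowed to vary.

\begin{dfn}
A \emph{special hierarchy} is a family of commuting functionals $H^i_m$, $m\ge1$, without terms of degree one, such that
\[
H^i_1=E^i_1,\qquad ZH^i_m=H^i_{m-1}\quad(m\ge2),\qquad H^i_m=E^i_m+(\text{terms of weight}>m).
\]
A term of weight $m+e$ in $H^i_m$ is said to have \emph{excess} $e$.
\end{dfn}

Let $\G$ be the group of transformations $e^{\p_G}$ with $G^{[0]}=0$ and $ZG=0$. Its elements commute with $\p$ and $Z$ and preserve the bracket. They differ from the identity by operators that raise both the degree and the weight by at least two. So $\G$ acts on special hierarchies, and it changes neither the terms of degree zero nor those of excess one.

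\begin{lem}\label{lem-orbit}
Two formal special deformations are equivalent if and only if they lie in the same $\G$-orbit.
\end{lem}
\begin{prf}
Suppose that $e^Y$ preserves $P$ and carries $H$ to $H'$. Then $Y$ preserves $P$, so $Y=\p_G$ for some $G$ by \cite{Ge,DMS}. Since $H'$ has no terms of degree one, $G^{[0]}$ commutes with all $H_C^{[0]}$. Its part of lowest weight then commutes with all $E^i_2$, so it is a sum of functions of one variable $u^i$. By induction on the weight, $G^{[0]}$ is a constant plus a series $\sum c_CH^{[0]}_C$. The flow of $\sum c_CH_C$ fixes $H$. Composing with it, we may assume that $G^{[0]}=0$.

Put $\mu=e^{\p_G}$. Then $\mu^{-1}Z\mu=Z+\p_B$, where $B$ and $ZG$ have the same part of lowest degree. Both $H$ and $\mu H$ are special, so $\p_BH_C=0$. Lemma \ref{lem-rigid} gives $B=0$, and hence $ZG=0$. The converse is clear.
\end{prf}

Fix the dispersionless limit $H^{[0]}$, with flows $\p^0_C$, and let $k\ge2$. Let $\cC_k$ be the space of $Z$-invariant functionals of degree $k-1$. Let $\cZ_k$ be the space of \emph{cocycles}, that is, of families $K_C$ of degree $k$ with
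\[
K^i_1=0,\qquad ZK^i_m=K^i_{m-1}\quad(m\ge2),\qquad \p^0_{C'}K_C=\p^0_CK_{C'} .
\]
The map $d:\cC_k\to\cZ_k$, $(dG)_C=\p^0_CG$, is injective by Lemma \ref{lem-rigid}. Put $\cH_k=\cZ_k/d\cC_k$. For the Riemann hierarchy we write $\cH_k^\pt$.

If two special deformations $H,H'$ agree in degrees $<k$, their difference in degree $k$ is a cocycle. If moreover $H'=e^{\p_G}H$ with $e^{\p_G}\in\G$, then the injectivity of $d$ forces $G$ to start in degree $\ge k-1$, and the cocycle is $-dG^{[k-1]}$. Consequently:
\begin{equation}\label{diff}
\text{the class of $(H'-H)^{[k]}$ in $\cH_k$ depends only on the $\G$-orbits of $H$ and $H'$.}
\end{equation}

\begin{rmk}\label{rmk-ring}
Lemma \ref{lem-rigid}, the definitions that follow Proposition \ref{prp-special}, and the constructions of the next two sections are valid with coefficients in any commutative $\C$-algebra $\Lambda$ in which the $\eta_i$ are invertible. They are also valid modulo terms of degree $>k$, brackets being taken modulo degree $>k+1$. The proofs are the same, and we will use this generality.
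\end{rmk}

\section{Bilinear flows on special hierarchies}\label{sec-flows}

Let $H$ be a special hierarchy. Define
\[
\rho^a_p=\sum_i\frac{\delta H^a_{p+1}}{\delta u^i}\quad(p\ge0),\qquad \rho^a_p=0\quad(p<0).
\]
Then $\rho^a_0=\eta_a$ and $Z\rho^a_p=\rho^a_{p-1}$. For $p\ge1$, $\rho^a_p$ is a density of $H^a_p$ whose part of lowest weight is $\eta_a(u^a)^p/p!$.

For $C=(i,m)$ we define fluxes $J^b_q(C)$, $q\in\mathbb Z$. They are zero if $m=1$. If $m\ge2$ and $q\ge1$, then $J^b_q(C)$ is the solution of $\p J=\p_C\rho^b_q$ without constant term. If $m\ge2$ and $q\le0$, we put
\[
J^b_q(C)=(-1)^q\,\eta_b\,\delta_{ib}\,\delta_{m+q,2}.
\]
In all cases $J^b_q(C)$ has weight $\ge m+q-2$, and
\begin{gather}
\p J^b_q(C)=\p_C\rho^b_q,\qquad \p_{C'}J^b_q(C)=\p_CJ^b_q(C'),\label{flux1}\\
ZJ^b_q(C)=J^b_q(C^-)+J^b_{q-1}(C)\qquad(m\ge2).\label{flux2}
\end{gather}
The second identity in \eqref{flux1} and the identity \eqref{flux2} hold after applying $\p$, because the flows commute and $[Z,\p_C]=\p_{C^-}$. So only constant terms have to be compared, and there are none in \eqref{flux1}. In \eqref{flux2} with $q\ge1$ they occur only for $m=2$, $q=1$, where both sides have the constant term $\eta_b\delta_{ib}$. For $q\le0$ both sides of \eqref{flux2} vanish.

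For $N\ge3$ and $a\ne b$ define
\begin{equation}\label{V}
\V^{ab}_N(H)_C=\sum_{p+q=N}(-1)^p\int\big(\rho^a_p\,J^b_q(C)-\rho^b_q\,J^a_p(C)\big).
\end{equation}
The sum runs over integers $p,q$ and has finitely many nonzero terms. The expression is homogeneous with respect to the degree. It has excess $\ge N-2$, and its terms of excess $e$ depend only on the terms of $H$ of excess $\le e-N+2$.

\begin{lem}\label{lem-tangent}
The family $\V_C=\V^{ab}_N(H)_C$ satisfies $\V^i_1=0$, $Z\V^i_m=\V^i_{m-1}$ for $m\geq2$, and $\{\V_C,H_{C'}\}+\{H_C,\V_{C'}\}=0$.
\end{lem}
\begin{prf}
The first identity is clear. The second follows from \eqref{flux2}, because the terms in which $p$ or $q$ is lowered cancel in the alternating sum. By \eqref{flux1},
\[
\p_{C'}\int\rho^a_pJ^b_q(C)-\p_C\int\rho^a_pJ^b_q(C')=\int\big(\p J^a_p(C')\,J^b_q(C)-\p J^a_p(C)\,J^b_q(C')\big).
\]
Integration by parts shows that the right hand side is symmetric in $(a,p)$ and $(b,q)$. Hence $\p_{C'}\V_C=\p_C\V_{C'}$, which is the third identity.
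\end{prf}

Call a map on special hierarchies \emph{triangular} if, for each $e$, it changes the terms of excess $e$ by an expression that depends only on terms of smaller excess.

\begin{prp}\label{prp-flow}
Let $\V=\sum_{a<b}r^{ab}\V^{ab}_N$, with constants $r^{ab}$. The equation $\dot H=\V(H)$ defines a one-parameter group of triangular bijections of the set of special hierarchies. They map $\G$-orbits to $\G$-orbits. The time one map changes nothing in excess $<N-2$, and in excess $N-2$ it adds $\V(E)$.
\end{prp}
\begin{prf}
Suppose that $H(t)$ is a special hierarchy over the ring $\C[t]/(t^l)$. Then $\V(H(t))$ is defined over this ring, and the equation determines $H(t)$ modulo $t^{l+1}$. By Lemma \ref{lem-tangent}, the $t$-derivatives of the defining conditions vanish modulo $t^l$. So these conditions hold modulo $t^{l+1}$. In this way we obtain a unique formal solution with a given initial value. By induction, its coefficient of $t^l$ has excess $\ge l(N-2)$. The solution is thus polynomial in $t$ in each excess, and $t$ can be given any value. The group property follows from uniqueness. This proves all assertions except the one on orbits.

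Let $\mu\in\G$ and $\hat H=\mu H$, with densities $\hat\rho$, fluxes $\hat J$ and flows $\hat\p_C=\mu\p_C\mu^{-1}$. Put $\rho'=\mu\rho$ and $J'=\mu J$. Then $\rho'$ and $\hat\rho$ are densities of the same functionals, and they agree in degrees $\le1$. Hence there are unique $\sigma^a_p$ of degree $\ge1$, vanishing for $p\le0$, such that
\[
\hat\rho^a_p=\rho'^a_p+\p\sigma^a_p,\qquad \hat J^a_p(C)=J'^a_p(C)+\hat\p_C\sigma^a_p,\qquad Z\sigma^a_p=\sigma^a_{p-1}.
\]
Substituting into \eqref{V} and integrating by parts, we obtain
\begin{gather*}
\V(\mu H)_C-\mu\V(H)_C=\hat\p_CB=-\p_B\hat H_C,\\
B=\sum_{a<b}r^{ab}\sum_{p+q=N}(-1)^p\int\big(\rho'^a_p\sigma^b_q-\rho'^b_q\sigma^a_p+\sigma^b_q\,\p\sigma^a_p\big).
\end{gather*}
The functional $B=B(\mu,H)$ has degree $\ge1$, and $ZB=0$ by the same cancellation as in Lemma \ref{lem-tangent}. Consider the system
\begin{equation}\label{pairs}
\dot H=\V(H),\qquad \dot\mu=-\p_{B(\mu,H)}\circ\mu .
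\end{equation}
Define the excess of a term of $\mu$ as the amount by which it raises the weight. The terms of excess $e$ on the right hand sides of \eqref{pairs} depend only on terms of $(\mu,H)$ of excess $\le e-N+2$. So, as above, \eqref{pairs} defines triangular bijections of the set of pairs $(\mu,H)$, which change nothing in excess $<N-2$. Along a solution, $\mu(t)H(t)$ satisfies $\frac{d}{dt}(\mu H)=\V(\mu H)$. By uniqueness it is the trajectory of $\hat H$.
\end{prf}

\begin{prp}\label{prp-Phi}
There is a triangular bijection $\Phi$ from the special deformations of the principal hierarchy of $M$ to the special deformations of $E$, with the following properties.
\begin{itemize}
\item[i)] It induces a bijection of $\G$-orbits, sends the undeformed hierarchy to $E$, and preserves the dispersion coefficients.
\item[ii)] If $H$ and $H'$ agree in degrees $<k$, then so do $\Phi H$ and $\Phi H'$, and $(\Phi H'-\Phi H)^{[k]}=\theta\big((H'-H)^{[k]}\big)$. Here $\theta$ is a linear map depending only on $M$, and $\theta-1$ raises the excess.
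\end{itemize}
\end{prp}
\begin{prf}
Consider a special hierarchy of degree zero that agrees with $E$ in excess $<N-2$. Let the polynomials $K_C(u)$ be the densities of its part of excess $N-2$. In this proof $\p_a=\p/\p u^a$. Two functionals $\int f(u)$ and $\int f'(u)$ commute if and only if their Hessians, regarded as endomorphisms by means of $\eta$, commute. The Hessian of $E^i_m$ is diagonal, with entries $\lambda^a_{C}=\delta_{ia}(u^i)^{m-2}/(m-2)!$ for $C=(i,m)$, $m\ge2$. So commutativity in excess $N-2$ reads
\[
(\lambda^a_{C'}-\lambda^b_{C'})\,\p_a\p_bK_C=(\lambda^a_C-\lambda^b_C)\,\p_a\p_bK_{C'}\qquad(a\neq b).
\]
Taking $C'=(a,2)$ we get
\begin{equation}\label{beta}
\p_a\p_bK_C=(\lambda^a_C-\lambda^b_C)\,\beta_{ab},\qquad \beta_{ab}=\p_a\p_bK^a_2=-\beta_{ba}.
\end{equation}
In particular $\p_b\p_cK^a_2=0$ for distinct $a,b,c$, so $\beta_{ab}$ depends only on $u^a,u^b$. Since $ZK^a_2=0$, it is a constant multiple of $(u^b-u^a)^{N-2}$.

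If all $\beta_{ab}$ vanish, then by \eqref{beta} each $K^i_m$ is a combination of the powers $(u^a)^{m+N-2}$. The operator $Z$ is injective on such combinations, so $K^i_m=0$ by induction on $m$.

On the other hand, \eqref{V} gives
\[
\V^{ab}_N(E)^a_2=-\eta_a\eta_b\int\frac{(u^b-u^a)^N}{N!},
\]
and $\V^{ab}_N(E)$ involves only $u^a$ and $u^b$. So this variation has $\beta_{ab}=\eta_a\eta_b(u^b-u^a)^{N-2}/(N-2)!$, and its other $\beta$'s vanish. Therefore, for suitable $r^{ab}$, the time one map $\Phi_N$ of Proposition \ref{prp-flow} removes $K$.

Apply this for $N=3,4,\dots$ in turn, starting from the principal hierarchy of $M$. The maps $\Phi_N$ are triangular and tend to the identity. Hence $\Phi=\lim\Phi_N\circ\dots\circ\Phi_3$ exists and has the inverse $\lim\Phi_3^{-1}\circ\dots\circ\Phi_N^{-1}$. The same is true of the maps on pairs defined by \eqref{pairs}. So $\Phi$ and $\Phi^{-1}$ respect orbits.

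Since \eqref{V} is homogeneous in the degree, $\Phi$ commutes with taking the dispersionless limit. For the same reason, $(\Phi H)^{[k]}$ is the sum of a linear expression in $H^{[k]}$, with coefficients depending only on $H^{[0]}$, and an expression in the terms of degree $<k$. Together with triangularity this gives ii). Finally, in excess one $\Phi$ adds only terms of degree zero, so it preserves the $a_i$.
\end{prf}

\section{Reduction to rank one}\label{sec-split}

Call a special deformation of $E$ \emph{split} if each $H^i_m$ depends only on $u^i$ and its derivatives. Split deformations are the direct sums $\bigoplus_iX^{(i)}$, given by $H^i_m=\eta_iX^{(i)}_m(u^i)$, of special deformations $X^{(i)}$ of the Riemann hierarchy.

\begin{prp}\label{prp-split}
Every $\G$-orbit of special deformations of $E$ contains a split one. Two split deformations lie in the same orbit if and only if their components do.
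\end{prp}
\begin{prf}
Denote by $L^i_m$ the flow of $E^i_m$. For a nonempty $S\subset\{1,\dots,n\}$, let $\F_S$ be spanned by the monomials that involve exactly the fields $u^i$, $i\in S$. The $L^i_m$ preserve $\F_S$, and they vanish on it if $i\notin S$. They are homogeneous in the weight, so we may argue with polynomials.

Let $\A_i^+$ be the space of differential polynomials in $u^i$ without constant term. It is a positively graded torsion-free module over $\C[L^i_2]$, because $L^i_2$ acts on it as $\p$. So it is free. Hence
\begin{equation}\label{free}
\F_S=\Big(\bigotimes_{i\in S}\A^+_i\Big)\Big/\Big(\sum_{i\in S}L^i_2\Big)\quad\text{is free over}\quad \C[L^i_2:i\in S]\Big/\Big(\sum_{i\in S}L^i_2\Big).
\end{equation}
In particular, $L^i_2$ is injective on $\F_S$ if $i\in S$ and $|S|\ge2$.

Suppose that $H$ is split in degrees $<k$, and let $K_C$ be the component of $H_C^{[k]}$ in $\F_S$. The brackets of the terms of lower degree in $H_C$ and $H_{C'}$ vanish unless $C$ and $C'$ have the same first index $i$. In that case they lie in $\F_{\{i\}}$. Apart from this case with $S=\{i\}$, commutativity therefore gives
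\begin{equation}\label{coc}
L_{C'}K_C=L_CK_{C'} .
\end{equation}
If $S=\{j\}$ and $i\neq j$, then $L^j_3K^i_m=0$, so $K^i_m=0$ by Lemma \ref{lem-rigid}.

Now let $S$ contain two indices $i\ne j$. We claim that $K^i_2\in L^i_2\F_S$. If $|S|\ge3$, then $L^i_2$ and $L^j_2$ are independent variables of the polynomial ring in \eqref{free}, and the claim follows from $L^j_2K^i_2=L^i_2K^j_2$. If $S=\{i,j\}$, then $\F_S/L^i_2\F_S=\F_{\{i\}}\otimes\F_{\{j\}}$. By \eqref{coc}, the class of $K^i_2$ in this space is killed by $L^i_3$ and by $L^j_3$. By Lemma \ref{lem-rigid} in rank one it has degree zero in both factors. Its degree is $k\ge2$, so it vanishes, and the claim is proved.

Write $K^i_2=L^i_2G_S$. Then \eqref{coc} gives $L^i_2(K_C-L_CG_S)=0$, so $K_C=L_CG_S$ for all $C$. Summing over $S$, we obtain
\[
H_C^{[k]}=K'_C+L_CG,\qquad K'^{\,i}_m\in\F_{\{i\}},\qquad \deg G=k-1 .
\]
The relation $ZH^i_2=E^i_1$ now gives $L^i_2(ZG)\in\F_{\{i\}}$ for all $i$. So $ZG$ has no component with $|S|\ge2$. Since $Z$ is surjective on the part of $\F_{\{i\}}$ of degree $k-1$, we can subtract elements of these spaces from $G$, and adjust $K'$, so that $ZG=0$. Then $e^{\p_G}H$ is split in degrees $\le k$. The first assertion follows by induction.

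For the second, let $e^{\p_G}\in\G$ carry one split deformation to another, and let $G'$ be the part of $G$ of lowest degree. Then $L^i_2G'\in\F_{\{i\}}$ for all $i$. So $G'=\sum G_i$ with $G_i\in\F_{\{i\}}$, and each $G_i$ is $Z$-invariant. Composing with $e^{-\p_{G'}}$, which acts componentwise, we raise the lowest degree of $G$. By induction, $e^{\p_G}$ acts componentwise. The converse is clear.
\end{prf}

Propositions \ref{prp-Phi} and \ref{prp-split} give the following theorem. Its last assertion is obtained by applying the first to deformations $H^{[0]}+K$, $K\in\cZ_k$, modulo degree $>k$.

\begin{thm}\label{thm-formal}
The map $(X^{(1)},\dots,X^{(n)})\mapsto\Phi^{-1}\big(\bigoplus_iX^{(i)}\big)$ induces a bijection from $n$-tuples of $\G$-orbits for the Riemann hierarchy to $\G$-orbits of formal special deformations for $M$. It is compatible with truncation in the degree and with change of the coefficient ring. It induces linear isomorphisms $(\cH^\pt_k)^n\cong\cH_k$.
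\end{thm}

\begin{prfn}{Theorem \ref{thm-A} i), ii)}
By Proposition \ref{prp-special} and Lemma \ref{lem-orbit}, formal equivalence classes are the same as $\G$-orbits of special deformations. By Proposition \ref{prp-hol}, whose proof uses only the formal results above, Taylor expansion identifies holomorphic $\G$-orbits with formal ones. So equivalent holomorphic special deformations also lie in one $\G$-orbit, and $\Def(M)$ is the same in both settings. Part ii) now follows from Theorem \ref{thm-formal}.

Two equivalent deformations can thus be carried to the same special Hamiltonians by transformations $e^Y$ with $\deg Y\ge2$. By Proposition \ref{prp-special} ii), their tau structures then differ by $\p_{\al,p}\p_{\beta,q}f$ for some $f\in\A$. So the logarithms of their tau functions differ by $f$, which proves i).
\end{prfn}

\section{Deformations of the Riemann hierarchy}\label{sec-riemann}

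In this section $n=1$ and $\eta=1$. We write $u_s=\p^su$, and $H_m$ for $H^1_m$. The Hamiltonians of a special deformation are polynomial in $u$ in each degree, because they are killed by a power of $Z$. Put
\[
\B_0=\C[u_1^{\pm1},u_2,u_3,\dots],\quad \B=\B_0[u],\quad \R_0=\C[u_2^{\pm1},u_3,\dots],\quad \R=\R_0[u].
\]
The bracket extends to $\F'=\B/\p\B$. The operator $\p$ raises the order of a pole in $u_1$, so polynomial functionals embed in $\F'$. A $Z$-invariant element of $\F'$ has a density in $\B_0$: if $Zb=\p b'$, write $b'=Zb''$ and replace $b$ by $b-\p b''$.

Besides the degree we use the \emph{length}, for which every $u_s$ with $s\ge0$ counts as one, and the grading
\[
\nu=3\cdot\text{length}-\text{degree},\qquad\text{that is,}\qquad \nu(u_s)=3-s .
\]
Note that $\nu(u_2)=1$ and $\nu(u_s)\le0$ for $s\ge3$. Hence
\begin{equation}\label{key}
\text{an element of $\R_0$ whose monomials have $\nu\ge0$ is a polynomial.}
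\end{equation}

For a polynomial $\phi(u)$ let $L_\phi$ be the flow $u_t=\phi(u)u_1$. It is the flow of $\int f(u)$, where $f''=\phi$. By the chain rule,
\[
L_\phi-\phi\,\p=\sum_{l\ge1}\phi^{(l)}(u)\,T_l,\qquad T_lu=0,\qquad T_lu_s=\frac{d^{s+1}}{dx^{s+1}}\frac{U^{l+1}}{(l+1)!}\Big|_{x=0},
\]
where $U=\sum_{s\ge1}u_sx^s/s!$. Consequently
\begin{equation}\label{Lphi}
L_\phi\int b=\int\Big(\sum_{l\ge1}\phi^{(l)}\,T_lb-\phi'u_1b\Big).
\end{equation}
The operators $L_\phi-\phi\p$ commute with each other, as one checks from $[L_\phi,L_\psi]=0$. So the derivations $T_l$ commute. The derivation $T_l$ raises the degree by $1$ and $\nu$ by $3l-1$. We have $T_1u_1=u_1^2$, $T_1u_2=3u_1u_2$, $T_2u_2=u_1^3$, and the other $T_l$ kill $u_1$ and $u_2$. Setting $u_1=0$ we obtain commuting derivations $W_l$ of $\R$, with
\[
W_lu_s=0\quad(s\le2l),\qquad W_lu_{2l+1}=(2l+1)!!\,u_2^{\,l+1}.
\]
Let $\I\subset\R_0$ be their common kernel.

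\begin{lem}\label{lem-W}
\begin{itemize}
\item[i)] Let $c_l\in\R_0$, $l\ge1$, be almost all zero and satisfy $W_lc_{l'}=W_{l'}c_l$. Then there is $Q\in\R_0$ with $W_lQ=c_l$ for all $l$.
\item[ii)] Setting $u_3=u_5=\dots=0$ gives an isomorphism $\I\cong\C[u_2^{\pm1},u_4,u_6,\dots]$.
\end{itemize}
\end{lem}
\begin{prf}
Each $W_l$ is locally nilpotent, since it lowers the nonnegative grading in which $u_s$ counts as $s-2$. The element $\tau_l=u_{2l+1}/((2l+1)!!\,u_2^{l+1})$ satisfies $W_l\tau_l=1$ and $W_{l'}\tau_l=0$ for $l'>l$.

i) Let $l$ be the largest index with $c_l\neq0$. Then $W_{l'}c_l=0$ for $l'>l$. So
\[
Q_l=\sum_{j\ge0}\frac{(-1)^j\tau_l^{j+1}}{(j+1)!}W_l^jc_l
\]
satisfies $W_lQ_l=c_l$ and $W_{l'}Q_l=0$ for $l'>l$. Subtract $W_{l'}Q_l$ from each $c_{l'}$ and use induction on $l$.

ii) The map $\pi_l=\sum_j\frac{(-\tau_l)^j}{j!}W_l^j$ is a ring homomorphism and a projection onto $\ker W_l$. It kills $u_{2l+1}$, fixes $u_s$ for $s\le2l$, and commutes with $W_{l'}$ for $l'>l$. It is the identity modulo $u_{2l+1}$. Hence $\pi=\pi_1\pi_2\cdots$ is well defined, projects $\R_0$ onto $\I$, kills all $u_{2l+1}$, and is the identity modulo these variables. So $\pi$ gives the inverse map.
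\end{prf}

For $b\in\B[u_2^{-1}]$, evaluate $b$ on the series $u(x)=u+\sum_{s\ge2}u_sx^s/s!$, which has a critical point at $x=0$. Let $\res\,b\in\R$ be the coefficient of $x^{-1}$ in the resulting Laurent series. The residue vanishes on total derivatives and on $\R[u_1]$, so it is defined on $\F'$. It preserves the length, lowers the degree by one and raises $\nu$ by one. For $Q\in\R$ we have
\[
\res\,(Q\,u_2/u_1)=Q .
\]

\begin{lem}\label{lem-res}
Let $G\in\F'$.
\begin{itemize}
\item[i)] We have $\res\,L_\phi G=\sum_{l\ge1}\phi^{(l)}(u)\,W_l\,\res\,G$.
\item[ii)] If all terms of $G$ have positive length and $\res\,G=0$, then $G$ is a polynomial functional.
\end{itemize}
\end{lem}
\begin{prf}
Let $G=\int b$. For $Q\in\R$ we have $\p(Qu_1^{-j})=-jQu_2u_1^{-j-1}+(\p Q)u_1^{-j}$, with $\p Q\in\R[u_1]$. Using this to lower the order of the pole, we can write, in the ring $\B[u_2^{-1}]$,
\[
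b=\p b'+Q\,\frac{u_2}{u_1}+b'',\qquad Q=\res\,G,\qquad b''\in\R[u_1].
\]
The first and the last term contribute to neither side of i). For the middle term use \eqref{Lphi}, and note that $\sum_l\phi^{(l)}T_l(u_2/u_1)=2\phi'u_2+\phi''u_1^2$ has no pole. This proves i).

For ii) we may assume that $G$ is homogeneous of length $\ell>0$. Since $Q=0$, the variational derivative $\delta G/\delta u=\delta b''/\delta u$ lies in $\B\cap\R[u_1]$. So it is a polynomial. By Euler's identity, $G=\ell^{-1}\int u\,\delta G/\delta u$.
\end{prf}

The next lemma is a form of the triangularity argument used in \cite{LZ,DLYZ}. Here $L_u$ is the flow $u_t=uu_1$.

\begin{lem}\label{lem-Lu}
For $k\ge2$, the operator $L_u$ maps the $Z$-invariant elements of $\F'$ of degree $k$ bijectively onto those of degree $k+1$.
\end{lem}
\begin{prf}
Let $\B_{0,k}$ be the part of $\B_0$ of degree $k$. The first space is $\B_{0,k}/\p\B_{0,k-1}$, and by \eqref{Lphi} the operator $L_u$ is induced by $T_1-u_1$. Take a monomial of degree $k$ with $j$ factors among $u_2,u_3,\dots$. The operator $u_1^{-1}T_1$ multiplies it by $k+j$ and adds monomials of the same degree and length with $j+1$ such factors. There are finitely many monomials of a given degree and length. So $T_1:\B_{0,k}\to\B_{0,k+1}$ is bijective for $k\ge1$, and $T_1-u_1$ is bijective for $k\ge2$. It remains to note that $(T_1-u_1)\p=\p T_1$.
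\end{prf}

\begin{prfn}{Theorem \ref{thm-A} iii)}
We first show that $\cH^\pt_k=0$ for odd $k\ge3$. Let $(K_m)$ be a cocycle of degree $k$. Write $L_m$ for the flow of $\int u^m/m!$, so that $L_3=L_u$. Since $L_3K_2=L_2K_3=0$, Lemma \ref{lem-rigid} gives $K_2=0$. So $K_3$ is $Z$-invariant. By Lemma \ref{lem-Lu}, $K_3=L_3G$ for a $Z$-invariant $G\in\F'$ of degree $k-1$. The terms of $K_3$ have length $\ge2$, so those of $G$ have length $\ge1$.

Each $K_m-L_mG$ is killed by $L_3$. By induction on $m$ it is $Z$-invariant, hence zero by Lemma \ref{lem-Lu}. Thus $L_\phi G$ is polynomial for all $\phi$, and Lemma \ref{lem-res} i) gives $\res\,G\in\I$. This residue has the odd degree $k-2$, so it vanishes by Lemma \ref{lem-W} ii). Therefore $G$ is polynomial and $K=dG$.

By Theorem \ref{thm-formal} and Proposition \ref{prp-hol}, $\cH_k=0$ for odd $k$ and every $M$, in both settings. Suppose that a special deformation has no terms of odd degree less than $k$, where $k$ is odd. Then its part of degree $k$ is a cocycle, so an element of $\G$ removes it without changing the lower degrees. The assertion follows by induction.
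\end{prfn}

\begin{rmk}
The generalized standard form of a deformation is unique \cite[Theorem 3.8]{BR}. For an even deformation it is therefore invariant under $u_s\mapsto(-1)^su_s$. So Theorem \ref{thm-A} iii) proves part 1 of the conjecture recalled in the Introduction, for all values of $a$.
\end{rmk}

\begin{prfn}{Theorem \ref{thm-C}}
\emph{Step 1: the parameters.} Let $\I_k$ be the subspace of $\I$ spanned by the homogeneous elements of degree $k-2$ with $\nu\ge8$. By Lemma \ref{lem-W} ii) it is zero for odd $k$. A monomial $u_2^{b_0}u_4^{b_1}u_6^{b_2}\cdots$ of degree $2g-2$ is determined by the partition with $b_j$ parts equal to $j$, for $j\ge1$. It has $\nu=g-1-3m$, where $m=\sum jb_j$. So $\I_{2g}=0$ for $g<9$, and $\dim\I_{2g}=N_g$ for $g\ge9$. Choose elements $I_k\in\I_k$.

\emph{Step 2: the ansatz.} Let $G$ be a series of functionals of positive degrees, with densities in $\B_0$ all of whose monomials have $\nu\ge7$. For a polynomial $f(u)$ put $\phi=f''$ and
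\[
H_f=e^{\p_G}\int f(u).
\]
These functionals commute in the completion of $\F'$, and $ZH_f=H_{f'}$. If $\phi$ is constant, then $H_f=\int f$. So it suffices to choose $G$ in such a way that all $H_f$ are polynomial in each degree. Then $H_m=H_{u^m/m!}$ is a special deformation.

We claim that for $k>0$
\begin{equation}\label{shape}
H_f^{[k]}=\int\sum_{l\ge1}\phi^{(l)}(u)\,b_l,\qquad b_l\in\B_0,\qquad \nu(b_l)\ge3l+6,
\end{equation}
where the sum is finite and the $b_l$ do not depend on $f$. Indeed, $\p_G\int f=-L_\phi G$ has this form by \eqref{Lphi}. Moreover, $\p_Gu=\p(\delta G/\delta u)$ lies in $\B_0$ in each degree and has $\nu\ge7-4=3=\nu(u)$. So $\p_G$ does not lower $\nu$, and it preserves the form \eqref{shape}.

To compute the residue of \eqref{shape}, expand $\phi^{(l)}(u(x))$ in powers of $u(x)-u$. Each additional derivative of $\phi$ comes with one such factor, which raises $\nu$ by $3$. We obtain
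\begin{equation}\label{cl}
\res\,H^{[k]}_f=\sum_{l\ge1}\phi^{(l)}(u)\,c_l,\qquad c_l\in\R_0,\qquad \deg c_l=k-1,\qquad \nu(c_l)\ge3l+7,
\end{equation}
again with a finite sum.

\emph{Step 3: the induction.} Suppose that $G$ has been chosen in degrees $<k-1$, is zero in higher degrees, and makes all $H_f$ polynomial in degrees $<k$. The part of degree $k+1$ of the identity $\{H_f,H_{\tilde f}\}=0$ shows that $L_{\tilde\phi}H^{[k]}_f-L_\phi H^{[k]}_{\tilde f}$ is polynomial. Taking residues and using Lemma \ref{lem-res} i), we find
\[
\sum_{l,l'}\phi^{(l)}\tilde\phi^{(l')}\big(W_{l'}c_l-W_lc_{l'}\big)=0
\]
for all $\phi,\tilde\phi$. Hence $W_{l'}c_l=W_lc_{l'}$.

By Lemma \ref{lem-W} i) there is $Q\in\R_0$ with $W_lQ=c_l$. We fix one such $Q$ for each family $(c_l)$, taking $Q=0$ if all $c_l$ vanish. Since $W_l$ raises the degree by $1$ and $\nu$ by $3l-1$, by \eqref{cl} we can take $Q$ of degree $k-2$ with $\nu(Q)\ge8$. By \eqref{key}, $Q$ and $I_k$ are then \emph{polynomials}. Therefore
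\[
G^{[k-1]}=\int(Q+I_k)\frac{u_2}{u_1}
\]
has its density in $\B_0$, with $\nu\ge7$, as the ansatz requires.

Adding $G^{[k-1]}$ to $G$ leaves the $H_f$ unchanged in degrees $<k$, and adds $-L_\phi G^{[k-1]}$ to $H_f^{[k]}$. By Lemma \ref{lem-res} i), the new residue is $\sum\phi^{(l)}(c_l-W_lQ)=0$. All terms of \eqref{shape} have positive $\nu$ and positive degree, hence positive length. So $H_f^{[k]}$ is polynomial by Lemma \ref{lem-res} ii). This completes the induction. The resulting deformation has no terms of degrees $1,\dots,17$, so $a=0$.

\emph{Step 4: inequivalence.} Suppose that two sequences $(I_k)$ and $(I'_k)$ first differ at $k$. The two deformations agree in degrees $<k$. In degree $k$ their Hamiltonians $H_3$ differ by $\pm L_uG_*$, where $G_*=\int(I_k-I'_k)u_2/u_1$. If they were equivalent, then by \eqref{diff} we would have $L_uG_*=L_uB$ for a polynomial $Z$-invariant $B$. Lemma \ref{lem-Lu} would give $G_*=B$. This is impossible, since $\res\,G_*=I_k-I'_k\neq0$.

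Finally, take $I_{2g}=-u_2^{g-1}/(3g-2)$, and let the other $I_k$ vanish. By \eqref{Lphi},
\begin{equation}\label{diag}
L_u\int\frac{u_2^g}{u_1}=(3g-2)\int u_2^g ,
\end{equation}
so we obtain \eqref{counter}. This deformation is nontrivial, because the zero sequence gives the undeformed hierarchy.
\end{prfn}

\section{Deformations with nonzero dispersion}\label{sec-DR}

In terms of the Fourier modes of $v^\al=\sum_bv^\al_be^{\sqrt{-1}\,bx}$, the Hamiltonians of the DR hierarchy of a partial cohomological field theory $c$ are
\[
H_{\al,p}=\sum_{g\ge0,\,N\ge2}\frac{(-1)^g}{N!}\sum_{b_1+\dots+b_N=0}\Big(\int_{\oM_{g,N+1}}\!\!\DR_g(0,b)\,\lambda_g\,\psi_1^p\,c_{g,N+1}(\p_{v^\al},\p_{v^{\al_1}},\dots,\p_{v^{\al_N}})\Big)\prod_{j=1}^Nv^{\al_j}_{b_j}.
\]
They commute, satisfy $ZH_{\al,p}=H_{\al,p-1}$, and reduce to the principal hierarchy in genus zero \cite{Bu,BDGR}. The terms of genus $g$ have degree $2g$. The class $\DR_g\lambda_g$ has complex degree $2g$, so a dimension count gives:
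\begin{equation}\label{count}
\text{the part of $c_{g,N+1}$ of complex degree $j$ contributes terms of excess $g+j$.}
\end{equation}

We use two results in rank one, with $\eta=1$ and $R=1$. In this case the $\G$-orbits are the classes under normal Miura transformations \cite[Sec.\,3.1]{BR}.
\begin{itemize}
\item[(a)] The hierarchy $\DR(\gamma,s)$ has $a=-\gamma/24$. Its Hamiltonian $H_3$ is in standard form; in particular, its terms of degree $\ge4$ involve only $u_2,u_3,\dots$. For $\gamma\neq0$, the coefficient of $u_2^h$ is a nonzero multiple of $s_h$ plus a function of $\gamma,s_2,\dots,s_{h-1}$ \cite[Theorem 3.9]{BR}.
\item[(b)] Every class in $\fD$ with $a\neq0$ contains exactly one of the hierarchies $\DR(\gamma,s)$ \cite[Corollary 1.3]{HI}.
\end{itemize}

\begin{prfn}{Theorem \ref{thm-B}}
The part of $c^{\gamma,s}$ of cohomological degree zero is that of $\omega^{\gamma,s}$. By \eqref{count} and (a), $\DR(\gamma,s)$ has the dispersion coefficients $a_i=-\gamma_i/24$. Fix $\gamma$ with nonzero entries. By (b) and Theorem \ref{thm-formal}, there is a unique $s'=(s'_{i,h})$ such that $\Phi\,\DR(\gamma,s)$ lies in the orbit of $\bigoplus_i\DR(\gamma_i,s'_i)$. We have to show that the map $s\mapsto s'$ is bijective.

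The class $\lambda_g$ factorizes over the vertices of a tree. The product $\lambda_g\ch_{2h-3}$ vanishes for $g<h$. Indeed, the Hodge bundle is zero for $g=0$, and otherwise it is pulled back from $\oM_{1,1}$ or $\oM_g$, whose dimension is less than $g+2h-3$. For $g=h$ the product is pulled back from a class of top degree on $\oM_h$.

Now let $s$ and $\bar s$ agree in the indices less than $h$, and put $\Delta_i=\bar s_{i,h}-s_{i,h}$. By the preceding remarks, the two DR hierarchies agree in degrees $<2h$. In degree $2h$ they differ by a cocycle $K$. It is a sum over trees with one vertex of genus $h$, which carries a class $\Delta_i\eta_i\gamma_i^h\ch_{2h-3}$, and with all other vertices of genus zero. Every edge and every nontrivial contribution of $R$ raises the cohomological degree. So \eqref{count} gives
\[
K=\bigoplus_i\Delta_i\gamma_i^h\,\kappa_h+(\text{terms of excess}>3h-3).
\]
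Here $\kappa_h$ is the cocycle of the Riemann hierarchy given by the class $\ch_{2h-3}$ in genus $h$. It is homogeneous of excess $3h-3$.

The component of $\kappa_h$ that corresponds to $H_3$ has length $h$ and degree $2h$. By (a) it is a nonzero multiple of $\int u_2^h$. Since $\res\int u_2^h/u_1\neq0$, Lemma \ref{lem-Lu} and \eqref{diag} show that $\kappa_h$ is not a coboundary.

By Proposition \ref{prp-Phi} ii), the images of the two hierarchies under $\Phi$ agree in degrees $<2h$. In degree $2h$ they differ by $\theta K$, which has the same part of excess $3h-3$ as $K$. We compare these images with the split representatives of their orbits, using \eqref{diff} and the isomorphism $\cH_k\cong(\cH^\pt_k)^n$ for $E$. If $s'$ and $\bar s'$ first differed at an index $h'<h$, the split representatives would differ in degree $2h'$ by a nonzero class, which is impossible. So they agree in the indices less than $h$, and $\theta K$ is cohomologous to
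\[
\bigoplus_i(\bar s'_{i,h}-s'_{i,h})\,\gamma_i^h\,\kappa_h .
\]
For $E$ the cohomology is graded by the excess. Comparing the parts of excess $3h-3$, we get $\bar s'_{i,h}-s'_{i,h}=\Delta_i$.

Thus $s'_{i,h}-s_{i,h}$ depends only on $\gamma$ and on the $s_{j,h'}$ with $h'<h$. The map $s\mapsto s'$ is therefore bijective. The assertion on holomorphic deformations follows from Proposition \ref{prp-hol}.
\end{prfn}

\section{Conclusion}\label{sec-concl}

The classification of tau-symmetric deformations of a semisimple principal hierarchy does not depend on the Frobenius manifold: it is the $n$-th power of the classification for the Riemann hierarchy. When the dispersion coefficients are nonzero, all deformations are DR hierarchies of Hodge type. When a dispersion coefficient vanishes, there are infinite-dimensional families of further deformations. The results of \cite{HI} enter only in Theorem \ref{thm-B}.

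We have not described the whole of $\fD$ at $a=0$. Theorem \ref{thm-C} gives a family of such classes, and we claim neither that it is exhaustive nor that $18$ is the lowest degree in which a counterexample can start. We also do not know whether these hierarchies come from partial cohomological field theories outside the Hodge family. Finally, we have worked with holomorphic or formal coefficients. Smooth coefficients, which are allowed in \cite{DLZ}, are covered only at the level of Taylor series.

\appendix

\section{From formal to holomorphic coefficients}

In this appendix we let the base point vary, in the manner of Gelfand--Kazhdan formal geometry.

\begin{prp}\label{prp-hol}
Taylor expansion at the origin induces isomorphisms between the holomorphic and the formal spaces $\cH_k$. It also induces a bijection between the $\G$-orbits of holomorphic and of formal special deformations.
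\end{prp}
\begin{prf}
Write $D=D_1\times D'$, where $D_1$ is the disc of the variable $v^1$. Let $\Lambda$ be the ring of holomorphic functions of $y=(y^2,\dots,y^n)\in D'$. Substituting $v=(0,y)+\xi$ and expanding in $\xi$, we turn holomorphic functionals into formal ones over $\Lambda$. The idempotents at $(0,y)$ are holomorphic in $y$, and their norms are invertible in $\Lambda$. The expanded calibration differs from the one normalized at $\xi=0$ by constants and a triangular substitution over $\Lambda$. So Theorem \ref{thm-formal} applies over $\Lambda$. We indicate the setting by writing $\cH_k(D)$, $\cH_k(\Lambda)$, and so on.

\emph{Step 1: the spaces $\cH_k$.} A cocycle of the Riemann hierarchy is determined by $K_3$, by Lemma \ref{lem-rigid}. This component is $Z$-invariant, so it lies in a finite-dimensional space. Hence $\cH^\pt_k$ is finite-dimensional, and $\cH_k(\Lambda)\cong(\cH_k^\pt)^n\otimes\Lambda$ is free of finite rank. Its fiber at $y=0$ is the formal space $\cH_k$ at the origin.

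The operators $\nabla_\al=\p/\p y^\al-\p/\p\xi^\al$, $\al\ge2$, form a flat connection. They commute with $\p$ and $Z$, are derivations of the bracket, and kill the expansions of holomorphic functionals. So they act on the exact sequence
\begin{equation}\label{exact}
0\to\cC_k(\Lambda)\to\cZ_k(\Lambda)\to\cH_k(\Lambda)\to0 .
\end{equation}
We consider the de Rham cohomology of $\nabla$.

For the module $\Lambda[[\xi^2,\dots,\xi^n]]$, the formal Poincar\'e lemma shows that the cohomology is concentrated in degree zero, where it consists of the expansions of holomorphic functions. The same then holds for the differential polynomials of a fixed degree that are polynomial in $\xi^1$, since they form a direct sum of such modules. It holds for the corresponding functionals too. Indeed, these are the cokernel of $\p$, whose kernel is zero or $\Lambda$, and the de Rham complex of $\Lambda$ is a resolution of $\C$. These functionals are exactly the ones killed by a power of $Z$, and $Z$ is surjective on them, both over $\Lambda$ and on $D$. It follows that $\cC_k(\Lambda)$ has $H^0=\cC_k(D)$ and $H^1=0$, and that the horizontal elements of $\cZ_k(\Lambda)$ form $\cZ_k(D)$.

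The module $\cH_k(\Lambda)$ is a flat vector bundle on a polydisc. So its $H^1$ vanishes, and its $H^0$ is the fiber at $y=0$. The long exact sequence of \eqref{exact} now proves the first assertion, and also gives
\begin{equation}\label{H1}
H^1\big(\cZ_k(\Lambda),\nabla\big)=0 .
\end{equation}

\emph{Step 2: extension by one degree.} Let $H$ be a holomorphic special deformation modulo degree $\ge k$, and suppose that its Taylor series at the origin extends to degree $k$. We claim that $H$ extends to degree $k$ on $D$.

Re-expanding the formal extension at $v=(0,y)+\xi$, we see that the expansion of $H$ over $\Lambda$ extends over $\hat\Lambda=\C[[y]]$. By Theorem \ref{thm-formal}, so do its $n$ components of rank one. For the Riemann hierarchy, the extension problem is a system of linear equations with complex coefficients. Each equation has finitely many unknowns, and here the right hand sides lie in $\Lambda$. Applying a $\C$-linear projection of $\hat\Lambda$ onto $\Lambda$ to a solution, we obtain a solution over $\Lambda$.

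By Theorem \ref{thm-formal} again, the expansion of $H$ extends over $\Lambda$ by some terms $K$ of degree $k$. The terms of lower degree are horizontal, so $\nabla K$ is a closed one-form with values in $\cZ_k(\Lambda)$. By \eqref{H1} we can make $K$ horizontal by subtracting a cocycle. Then $K$ comes from $D$, and the claim follows.

\emph{Step 3: the orbits.} Suppose that two holomorphic special deformations have Taylor series in the same orbit, and that they agree in degrees $<k$. By \eqref{diff} their difference in degree $k$ is formally a coboundary. By Step 1 it is a coboundary on $D$, so a holomorphic element of $\G$ removes it. Induction on $k$ proves injectivity.

Let $X$ be a formal special deformation. Suppose that, after moving $X$ in its orbit, it agrees in degrees $<k$ with a holomorphic $H$ defined in these degrees. By Step 2, $H$ extends to degree $k$. By Step 1, the difference $(X-H)^{[k]}$ is the sum of a holomorphic cocycle and a formal coboundary. We add the former to $H$ and remove the latter from $X$. Induction on $k$ proves surjectivity.
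\end{prf}

\end{document}
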